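\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[Disjoint minimal graphs]{Disjoint minimal graphs\\ (Meeks' conjecture in all dimensions)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many minimal graphs with zero boundary values can stand over pairwise disjoint domains of $\R^n$. Meeks conjectured that in the plane the answer is two. The best upper bounds known to us are three in the plane and $\mathrm{e}(n+1)^2$ in $\R^n$. We prove that the answer is two in every dimension, with no assumption on the domains or on the growth of the graphs. We also show that if there are two graphs, then both grow at least linearly.

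The graphs are treated as the phases of one segregated state, and the phases are compared two at a time. The main new tool is a differential inequality for the hyperbolic distance between two Euclidean minimal hypersurfaces in a half-space. It leads to a minimization problem whose minimizers stay away from the free boundary at every large scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$, and write
\[
\cM v=\operatorname{div}\frac{\nabla v}{\sqrt{1+|\nabla v|^2}}.
\]
We first recall the classical problem. A domain $\Omega\subsetneq\R^n$ \emph{supports a minimal graph} if there is $v\in C^2(\Omega)\cap C(\overline\Omega)$, not identically zero, such that
\begin{equation}\label{eq:classical}
\cM v=0\ \text{ in }\Omega,\qquad v=0\ \text{ on }\partial\Omega .
\end{equation}
Two complementary half-spaces support minimal graphs. For the Laplacian in place of $\cM$, narrow sectors give any number of disjoint domains with this property. For $\cM$, Nitsche \cite{Nit65} showed that no plane sector of opening less than $\pi$ supports a graph. Meeks conjectured that at most two pairwise disjoint plane domains can support minimal graphs; see \cite{LW01,Spr02,Tka09}.

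The question is connected with the proof of the uniqueness of the helicoid by Meeks and Rosenberg \cite{MR05}, where finiteness is needed for graphs of bounded gradient. Li and Wang \cite{LW01} proved finiteness in general and in all dimensions, with a bound exponential in $n$. Spruck \cite{Spr02} obtained the bound two in the plane under additional assumptions on the behaviour at infinity. The growth of a single graph was studied by Weitsman \cite{Wei05}. The best general bounds that we know of are due to Tkachev \cite{Tka09}: three for $n=2$, and $\mathrm{e}(n+1)^2$ for all $n$.

We formulate the problem in terms of \emph{segregated states} \cite{CTV05}, that is, tuples of non-negative functions with $u_iu_j=0$ for $i\ne j$.

\begin{definition}\label{def:system}
A \emph{system of $m$ disjoint minimal graphs} is a segregated state $(u_1,\dots,u_m)$ of continuous functions on $\R^n$ such that each set $D_i=\{u_i>0\}$ is non-empty, and $u_i$ is smooth and satisfies $\cM u_i=0$ in $D_i$.
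\end{definition}

Solutions of \eqref{eq:classical} on $m$ disjoint domains give such a system: take a non-zero positive or negative part of each, and extend it by zero. Nothing is assumed about $\partial D_i$, about the topology of $D_i$, or about the size of $u_i$ and $\nabla u_i$.

Our main result proves the conjecture and extends it to all dimensions.

\begin{theorem}\label{thm:main}
For every $n\ge2$, a system of $m$ disjoint minimal graphs over $\R^n$ has $m\le2$.
\end{theorem}

On the way we obtain a growth estimate.

\begin{theorem}\label{thm:growth}
In a system of $m\ge2$ disjoint minimal graphs, every $u_i$ satisfies
\[
\liminf_{R\to\infty}\ \frac1R\max_{|x|\le R}u_i(x)>0 .
\]
\end{theorem}

The pair $(x_1^+,x_1^-)$ shows that both theorems are sharp. The following consequence is of interest for $n\ge8$, where entire solutions need not be affine.

\begin{corollary}\label{cor:nodal}
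Let $v$ be a non-constant solution of $\cM v=0$ in $\R^n$, and let $c$ be a value of $v$. Then $\{v>c\}$ and $\{v<c\}$ are both connected.
\end{corollary}

Segregated states also appear in the work of Kow, Shahgholian and Sj\"odin \cite{KSS26} on multiphase quadrature domains. They observe that a multiphase solution need not minimize the energy among all segregated states, but does so in a constrained class. They then compare states by an argument in which only two phases interact at each point, so that junctions never have to be examined. Their existence results depend on keeping the sources away from the free boundary of a constrained minimizer.

Our proof has a loosely similar outline. Constrained minimality gives compactness (Section~\ref{sec:states}). The phases are then compared in pairs through a minimization problem, and the main point is to keep the minimizer away from the free boundary (Section~\ref{sec:min}). The estimates of \cite{KSS26} do not apply here, because our equation is nonlinear and there is no transmission condition between the phases.

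Our main tool is an inequality for the function
\begin{equation}\label{eq:rho}
\rho(X,Y)=\frac{|X-Y|^2}{st},\qquad X=(x,s),\quad Y=(y,t),
\end{equation}
on the upper half-space. Here $\rho=4\sinh^2(d/2)$, where $d$ is the hyperbolic distance. On two nearly flat graphs $1/\rho$ is close to $u_i(x)u_j(y)/|x-y|^2$, a pointwise relative of the product of Alt, Caffarelli and Friedman \cite{ACF84}. Unlike that product, $\rho$ remains useful when the graphs are steep.

Minimizing the distance between two minimal hypersurfaces is an idea of Frankel \cite{Fra66}. Two-point maximum principles are surveyed in \cite{And15}. Reflection in the bisector of the two points appears in \cite{Bre13}, and coupling arguments on two minimal surfaces appear in \cite{Nee09}. Our penalization by a square root is modelled on \cite{IL90}.

\section{Segregated states and their limits}\label{sec:states}

Let $\HH=\R^n\times(0,\infty)$. We write $z$ for the last coordinate of $\R^{n+1}$ and $e$ for the corresponding unit vector. Given a system of disjoint minimal graphs, put
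\[
E_i=\{(x,z)\in\HH:\ z\le u_i(x)\},\qquad \Sigma_i=\HH\cap\partial E_i,\qquad \Sigma=\bigcup_i\Sigma_i .
\]
The sets $E_i$ are disjoint and relatively closed in $\HH$. The set $\Sigma$ is a smooth, properly embedded, two-sided minimal hypersurface of $\HH$. It is stable, since the vertical component of its upward normal is a positive Jacobi field.

The union of the $E_i$ need not minimize perimeter. However, the state is minimizing under the constraint that each phase stays over its own domain. This is the usual calibration argument.

\begin{lemma}\label{lem:constrained}
Let $U\Subset\HH$ be open. Let $F$ be a set of locally finite perimeter with $F\triangle E_i\Subset U\cap(D_i\times\R)$. Then $\Per(E_i;U)\le\Per(F;U)$. Consequently, for every ball $B_r(X)\Subset\HH$,
\begin{equation}\label{eq:bounds}
\cH^n(\Sigma\cap B_r(X))\le C_nr^n,\qquad
|E_i\cap B_r(X)|\ge c_nr^{n+1}\ \text{ if }X\in E_i .
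\end{equation}
\end{lemma}

\begin{proof}
The unit field $(-\nabla u_i,1)/\sqrt{1+|\nabla u_i|^2}$ is divergence free in $D_i\times\R$, and on $\Sigma_i$ it is the outer normal of $E_i$. The divergence theorem gives the first assertion.

The choice $F=E_i\setminus B_r(X)$ is admissible, and gives
\[
\cH^n(\Sigma_i\cap B_r(X))\le\cH^n(E_i\cap\partial B_r(X))\quad\text{for almost every }r.
\]
Summing over $i$ proves the area bound, since the $E_i$ are disjoint. If $X\in E_i$, then $f(r)=|E_i\cap B_r(X)|$ is positive, and the isoperimetric inequality gives $f^{n/(n+1)}\le Cf'$. Integration proves the volume bound.
\end{proof}

We use two results from geometric measure theory. For the monotonicity formula and other basic facts on varifolds we refer to \cite{Sim83}.

\smallskip
\noindent\emph{Compactness} (Schoen and Simon \cite{SS81}). Let $M_k$ be smooth, properly embedded, two-sided stable minimal hypersurfaces in open sets exhausting $O\subset\R^{n+1}$, with locally uniformly bounded areas. Then a subsequence converges to a stationary integral varifold in $O$. Its support $S$ is a smooth embedded minimal hypersurface $\reg S$ outside a closed set $\sing S$ of dimension at most $n-7$, which is empty for $n\le6$. A point of $S$ is regular if some tangent cone there is supported in a hyperplane.

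\smallskip
\noindent\emph{Maximum principle} (Ilmanen \cite{Ilm96}). If the supports of two stationary integral $n$-varifolds in $O$ meet in a set of $\cH^{n-2}$-measure zero, then they are disjoint.

\smallskip
Consider maps $A_k(X)=(X-a_k)/r_k$ of one of two kinds. Either $a_k=0$, and then we set $O=\HH$; or $z(a_k)/r_k\to\infty$, and then we set $O=\R^{n+1}$. By \eqref{eq:bounds}, along a subsequence $A_k\Sigma$ converges to a varifold $V$ with support $S$ as above. We may also assume that each $A_kE_i$ converges in $O$, in the sense of Kuratowski, to a relatively closed and possibly empty set $K_i$. By the monotonicity formula $A_k\Sigma\to S$ in the same sense.

We call $(V,K_1,\dots,K_m)$ a \emph{limit configuration} in $O$. It is a \emph{blow-down} if $a_k=0$ and $r_k\to\infty$.

\begin{lemma}\label{lem:limit}
Every limit configuration has the following properties.
\begin{enumerate}
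\item[(a)] If $(x,z)\in K_i$, then $K_i$ contains all points $(x,z')\in O$ with $z'<z$. Every ball centred in $K_i$ meets $K_i$ in a set of positive volume.
\item[(b)] Each component of $O\setminus S$ is contained in $K_i$ or disjoint from it. For $i\ne j$ we have $K_i\cap K_j\subset S$, so $K_i\cap K_j$ has zero volume.
\item[(c)] Each component $\Gamma$ of $S$ is relatively open in $S$ and has connected regular part. If $\Gamma$ meets $K_i$, then $\Gamma\subset K_i$.
\item[(d)] If $S$ is connected or empty, then $O\setminus S$ has at most two components.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definition of $E_i$ and from \eqref{eq:bounds}.

For (b), let $B\Subset O\setminus S$ be an open ball. For large $k$ it misses $A_k\Sigma$. If $B$ meets $K_i$, it therefore lies in $A_kE_i$ for all large $k$. Hence it lies in $K_i$ and misses $K_j$ for $j\ne i$.

Since $\cH^{n-1}(\sing S)=0$ and the area bound passes to $V$, a cut-off argument shows that each component of $\reg S$ is stationary in $O$. By monotonicity, only finitely many of them meet a given compact set. Their closures are disjoint by Ilmanen's theorem, and they cover $S$. This proves the first sentence of (c).

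Let $U$ be a component of $O\setminus S$ whose closure meets $\Gamma$. We claim that $\Gamma\subset\overline U$. Take a ball $B$ centred at a point of $\overline U\cap\Gamma$, with $B\cap S\subset\Gamma$. The set $B\setminus\sing S$ is connected, meets $U$, and is not contained in $U$. So it contains a point of $\partial U$, which is a regular point of $\Gamma$. The set of regular points of $\Gamma$ that lie in $\overline U$ is open and closed in $\reg\Gamma$, and the claim follows.

Now let $X\in\Gamma\cap K_i$, and take a ball $B$ centred at $X$ with $B\cap S\subset\Gamma$. By (a) and (b), some component $U\subset K_i$ of $O\setminus S$ meets $B$. Then $\overline U$ meets $\Gamma$, so $\Gamma\subset\overline U\subset K_i$. This completes (c).

Finally, if $S$ is connected and non-empty, the claim shows that $S$ lies in the closure of every component of $O\setminus S$. A regular point lies in the closure of at most two components, which proves (d).
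\end{proof}

\section{A minimization problem}\label{sec:min}

For distinct points $X=(x,s)$ and $Y=(y,t)$ of $\HH$, put
\[
w=X-Y,\qquad L=|w|,\qquad \Phi=\log\rho=2\log L-\log s-\log t .
\]
The Euclidean gradients of $\Phi$ in $X$ and in $Y$ are
\[
g=\frac{2w}{L^2}-\frac es,\qquad g'=-\frac{2w}{L^2}-\frac et .
\]
Let $T\xi=\xi-2(\xi\cdot w)w/L^2$ be the reflection in $w^\perp$. Since $e\cdot w=s-t$, we have
\begin{equation}\label{eq:g}
Tg=\frac ts\,g',\qquad |g|^2=\frac{L^2+4st}{s^2L^2}=\frac1{s^2}\Big(1+\frac4\rho\Big).
\end{equation}
In particular $g$ and $g'$ never vanish.

Next we compute the second derivative $Q(\xi,\zeta)$ of $\Phi$ in the direction $(\xi,\zeta)$. Put $b=2w\cdot\xi/L^2$ and $b'=-2w\cdot\zeta/L^2$. Then $|\xi-\zeta|^2=|\xi-T\zeta|^2+bb'L^2$, so
\begin{align*}
Q(\xi,\zeta)&=\frac{2|\xi-\zeta|^2}{L^2}-(b+b')^2+\frac{(e\cdot\xi)^2}{s^2}+\frac{(e\cdot\zeta)^2}{t^2}\\
&=\frac{2|\xi-T\zeta|^2}{L^2}+\Big(\frac{(e\cdot\xi)^2}{s^2}-b^2\Big)+\Big(\frac{(e\cdot\zeta)^2}{t^2}-b'^2\Big).
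\end{align*}
We have $b=g\cdot\xi+e\cdot\xi/s$ and $b'=g'\cdot\zeta+e\cdot\zeta/t$. Therefore
\begin{equation}\label{eq:Q}
Q(\xi,\zeta)=\frac{2|\xi-T\zeta|^2}{L^2}-(g\cdot\xi)^2-\frac2s(g\cdot\xi)(e\cdot\xi)
\qquad\text{if }g'\cdot\zeta=0 .
\end{equation}

On a minimal hypersurface $M\subset\HH$ we write $\nabla$ for the tangential gradient, and we set
\[
\cL\varphi=\Delta_M\varphi+\frac2z\,\nabla z\cdot\nabla\varphi .
\]
Minimality, gradients and Laplacians always refer to the Euclidean metric.

\begin{lemma}\label{lem:twopoint}
Let $M,M'\subset\HH$ be smooth minimal hypersurfaces, and let $\varphi\in C^2(M)$. Suppose that $\Phi(X,Y)-\varphi(X)$ has a local minimum on $M\times M'$ at a pair of distinct points $(X,Y)$. Let $\omega\in[0,\pi/2]$ be the angle between $g$ and the normal line of $M$ at $X$. Then, at $X$, we have $|\nabla\varphi|=|g|\sin\omega$ and
\begin{equation}\label{eq:twopoint}
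\cL\varphi\le(\kappa-1)|\nabla\varphi|^2,\qquad
\kappa=\frac{4s^2}{(1+\cos\omega)(L^2+4st)} .
\end{equation}
Here
\begin{equation}\label{eq:kappa}
\kappa\le4\qquad\text{and}\qquad\kappa\le\frac{s}{(1+\cos\omega)\,t}.
\end{equation}
If $\varphi$ is constant, then the second fundamental form of $M$ vanishes at $X$.
\end{lemma}

\begin{proof}
At the minimum, $\nabla\varphi$ is the tangential part of $g$, and $g'$ is normal to $M'$. By \eqref{eq:g}, $T$ maps $g^\perp$ onto the tangent space of $M'$ at $Y$.

Choose orthonormal bases $(\xi_a)$ of the tangent space of $M$ at $X$ and $(f_a)$ of $g^\perp$, such that $\xi_a=f_a$ for $a<n$ and $\xi_n\cdot f_n=\cos\omega$. Then the vectors $\zeta_a=Tf_a$ form an orthonormal basis of the tangent space of $M'$ at $Y$.

Let $A$ and $A'$ be the vector-valued second fundamental forms. Differentiating twice along a pair of geodesics with initial velocities $\xi$ and $\zeta$ gives
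\begin{equation}\label{eq:hess}
\nabla^2\varphi(\xi,\xi)\le Q(\xi,\zeta)+g\cdot A(\xi,\xi)+g'\cdot A'(\zeta,\zeta).
\end{equation}
We take $(\xi,\zeta)=(\xi_a,\zeta_a)$ and sum over $a$. The curvature terms drop out by minimality, and \eqref{eq:Q} yields
\[
\Delta_M\varphi\le\frac{4(1-\cos\omega)}{L^2}-|\nabla\varphi|^2-\frac2s\,\nabla z\cdot\nabla\varphi .
\]
By \eqref{eq:g},
\[
\frac{4(1-\cos\omega)}{L^2}=\frac{4|\nabla\varphi|^2}{(1+\cos\omega)L^2|g|^2}=\kappa|\nabla\varphi|^2 .
\]
This proves \eqref{eq:twopoint}. The bounds \eqref{eq:kappa} follow from $L^2+4st\ge(s+t)^2\ge4st$.

Suppose that $\varphi$ is constant. Then $\omega=0$, and \eqref{eq:hess} reads
\[
0\le\frac{2|\xi-T\zeta|^2}{L^2}+g\cdot A(\xi,\xi)+g'\cdot A'(\zeta,\zeta).
\]
For $\zeta=T\xi$ the right-hand side is a non-negative quadratic form in $\xi$ with zero trace, so it vanishes. Applying the inequality to $((1+\tau)\xi,T\xi)$ now gives
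\[
0\le2\tau\,g\cdot A(\xi,\xi)+O(\tau^2)
\]
for both signs of $\tau$. Since $g$ is a non-zero normal vector, $A=0$ at $X$.
\end{proof}

For $i\ne j$ we define
\[
\rho_{ij}=\inf_{E_i\times E_j}\rho\ \ge0 .
\]
The function $\rho$ is invariant under dilations about the origin. The next proposition says that at every large scale this infimum is almost attained at a definite height above the free boundary.

\begin{proposition}\label{prop:interior}
Suppose that $\overline{D_i}\cap\overline{D_j}=\emptyset$. Then there is a compact set $\mathcal K\subset\HH\times\HH$ with the following property. For every $\eta>0$ and all sufficiently large $R$, there are $X\in R^{-1}E_i$ and $Y\in R^{-1}E_j$ such that
\[
(X,Y)\in\mathcal K\qquad\text{and}\qquad\rho(X,Y)\le\rho_{ij}+\eta .
\]
\end{proposition}

\begin{proof}
Put
\[
h=\rho^{1/4},\qquad h_*=\rho_{ij}^{1/4},\qquad \rho_0=(h_*+3)^4,\qquad \sigma=\frac1{2(\rho_0+4)} .
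\]
Let $\eps\in(0,1)$ be so small that
\[
\theta:=20(h_*+3)\eps\le\frac\sigma2 .
\]
In particular $\theta<1/10$. For all large $R$ there is a pair in $R^{-1}E_i\times R^{-1}E_j$ with $|X|\le1$ and $h\le h_*+\eps$. Fix such an $R$. The dilated sets come from the system $R^{-1}u_k(Rx)$, so we drop $R$ from the notation.

We minimize
\[
J(X,Y)=h(X,Y)+\eps\psi(X),\qquad\psi(X)=|X|^2-\sqrt{z(X)},
\]
over $E_i\times E_j$.

\smallskip
\emph{Step 1: a minimizer exists.} The pair just chosen has $J\le h_*+2\eps$. Any pair with this property has $\psi(X)\le2$. Since also $\psi\ge-1$, it satisfies
\begin{equation}\label{eq:apriori}
|X|\le2,\qquad h\le h_*+3\eps,\qquad \rho\le\rho_0,\qquad \frac st+\frac ts\le\rho+2 .
\end{equation}
The last inequality is $(s-t)^2\le L^2=\rho st$.

These pairs form a bounded set. Since $\overline{D_i}$ and $\overline{D_j}$ are disjoint, $L$ has a positive lower bound on this set. Hence so do $st=L^2/\rho$, $s$ and $t$. Thus $J$ attains its minimum $J_0$ at some pair $(X,Y)$, and \eqref{eq:apriori} holds there.

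It remains to bound $s$ from below independently of $\eps$ and $R$. From now on all quantities are evaluated at $(X,Y)$.

\smallskip
\emph{Step 2: first-order conditions.} The full gradient $D\psi$ satisfies
\[
|D\psi|\le4+\frac1{2\sqrt s}\le\frac7{\sqrt s},\qquad s|D\psi|\le10 .
\]
By \eqref{eq:g} we have $s|g|\ge2/h^2$, and so
\begin{equation}\label{eq:small}
\frac{4\eps}{h}|D\psi|\le20\eps h\,|g|\le\theta|g| .
\end{equation}
The gradients of $J$ in $X$ and $Y$ are $\frac h4(g+\frac{4\eps}hD\psi)$ and $\frac h4g'$. They do not vanish, so $X\in\Sigma_i$ and $Y\in\Sigma_j$. Either point can be moved downwards within its set. Therefore
\begin{equation}\label{eq:down}
e\cdot g\le\theta|g|,\qquad e\cdot g'\le0 .
\end{equation}

Near $X$, put $\varphi=4\log(J_0-\eps\psi)$. Then $\Phi-\varphi$ has a local minimum on $\Sigma_i\times\Sigma_j$ at $(X,Y)$, so Lemma~\ref{lem:twopoint} applies with $M=\Sigma_i$. At $X$ we have
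\begin{equation}\label{eq:phi}
\nabla\varphi=-\frac{4\eps}h\nabla\psi,\qquad
\cL\varphi=-\frac{4\eps}h\cL\psi-\frac14|\nabla\varphi|^2 .
\end{equation}
In particular $\sin\omega\le\theta$ by \eqref{eq:small}.

\smallskip
\emph{Step 3: the graph is not flat at $X$.} We claim that
\begin{equation}\label{eq:slope}
|\nabla z|\ge\sigma .
\end{equation}
We first show that $\lambda:=|s-t|/L\le4/5$.

If $t\ge s$, the second inequality in \eqref{eq:down} says that $2t(t-s)\le L^2$. Hence $\lambda^2\le1/2$.

If $s>t$, then $s|g|\le1+2s/L$, and the first inequality in \eqref{eq:down} gives
\[
\frac{2s}L(\lambda-\theta)\le1+\theta .
\]
Since $s/L\ge\lambda$ and $\theta<1/10$, this is impossible for $\lambda\ge4/5$.

Thus $|x-y|\ge3L/5$. By \eqref{eq:apriori},
\[
L^2+4st=(\rho+4)st\le(\rho_0+4)^2s^2 .
\]
So the horizontal part of $g/|g|$ has length
\[
\frac{2|x-y|\,s}{L\sqrt{L^2+4st}}\ge\frac1{\rho_0+4}=2\sigma .
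\]
One of the unit normals of $\Sigma_i$ at $X$ lies within distance $2\sin(\omega/2)\le2\theta\le\sigma$ of $g/|g|$. The horizontal part of a unit normal has length $|\nabla z|$. This proves \eqref{eq:slope}.

\smallskip
\emph{Step 4: the height of $X$.} Combining \eqref{eq:twopoint} and \eqref{eq:phi}, we obtain
\[
-\cL\psi\le4\eps\,\frac{\kappa-3/4}{h}\,|\nabla\psi|^2 .
\]
If $h\le1/2$, then $s/t\le4/3$ by \eqref{eq:apriori}. As $\cos\omega\ge9/10$, \eqref{eq:kappa} then gives $\kappa<3/4$. If $h\ge1/2$, we use $\kappa\le4$. In both cases
\[
-\cL\psi\le26\eps|\nabla\psi|^2\le\frac{26\cdot49}{s}.
\]
On the other hand, the coordinate functions are harmonic on $\Sigma_i$. Hence
\[
\cL|X|^2=2n+\frac4s\,\nabla z\cdot X\le2n+\frac8s,\qquad
\cL\sqrt z=\frac34s^{-3/2}|\nabla z|^2 .
\]
Using \eqref{eq:slope} and $s\le2$, we conclude that
\[
\frac34\sigma^2s^{-3/2}\le\frac{4n+1282}{s}.
\]
So $s\ge c$, where $c>0$ depends only on $n$ and $\rho_{ij}$.

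The set $\mathcal K=\{|X|\le2,\ s\ge c,\ \rho\le\rho_0\}$ is compact in $\HH\times\HH$ and contains $(X,Y)$. Since $h\le h_*+3\eps$ and $\eps$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{thm:growth}}\label{sec:growth}

Choose constants $0<c_i<\sup u_i$ and replace each $u_i$ by $(u_i-c_i)^+$. This gives a smaller system with the same number of phases. Its sets $\overline{D_i}$ are pairwise disjoint, because $\{u_i\ge c_i\}\subset\{u_i>0\}$ for the original functions. We keep this normalization in the present section and the next.

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Apply Proposition~\ref{prop:interior} to $i$ and any $j\ne i$, with $\eta=1$. For all large $R$ it gives a point $(x,s)\in R^{-1}E_i$ with $|x|\le C$ and $s\ge c$, where $c,C>0$ do not depend on $R$. This means that $u_i(Rx)\ge cR$.
\end{proof}

We record the form of the proposition that is needed for Theorem~\ref{thm:main}.

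\begin{corollary}\label{cor:attained}
In every blow-down and for all $i\ne j$, the function $\rho$ attains its minimum on $K_i\times K_j$, and the minimum equals $\rho_{ij}$.
\end{corollary}

\begin{proof}
By scale invariance and continuity, $\rho\ge\rho_{ij}$ on $K_i\times K_j$. Apply Proposition~\ref{prop:interior} with $R=r_k$ and with $\eta=\eta_k$ tending to zero sufficiently slowly. The resulting pairs lie in $\mathcal K$. Any of their limit points belongs to $K_i\times K_j$ and has $\rho=\rho_{ij}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Fix a blow-down of a system with $m\ge2$, and let
\[
P_i=\{x\in\R^n:\ (x,z)\in K_i\text{ for all }z>0\}.
\]
We first show that each phase either has infinite height or covers a half-space.

\begin{lemma}\label{lem:alternative}
For each $i$, at least one of the following holds.
\begin{enumerate}
\item[(i)] $P_i\ne\emptyset$.
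\item[(ii)] There is an open half-space $\Pi_i\subset\R^n$ such that, for each $x\in\Pi_i$, the point $(x,z)$ is interior to $K_i$ for all small $z>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $j\ne i$. By Corollary~\ref{cor:attained} there is $(X,Y)\in K_i\times K_j$ with $\rho(X,Y)=\rho_{ij}$.

\smallskip
\emph{Case 1: $\rho_{ij}=0$.} Then $X\in K_i\cap K_j\subset S$. By Lemma~\ref{lem:limit}(c), the component $\Gamma$ of $S$ through $X$ lies in $K_i\cap K_j$. By Lemma~\ref{lem:limit}(a),(b), the set of points below $\Gamma$ has zero volume. Hence $e$ is tangent to $\Gamma$ at every regular point.

The vertical projection of $\reg\Gamma$ has positive $\cH^{n-1}$-measure, while that of $\sing S$ has measure zero. So some ray $\{x\}\times(0,\infty)$ meets $\Gamma$ and misses $\sing S$. Its intersection with $\Gamma$ is closed in the ray. It is also open, because $e$ is tangent to $\reg\Gamma$. Therefore the whole ray lies in $\Gamma\subset K_i$, and (i) holds.

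\smallskip
\emph{Case 2: $\rho_{ij}>0$.} We begin with a remark. Let $Y'$ be a point of $K_j$ that is hyperbolically nearest to some $X'\notin K_j$. Then $Y'\in\partial K_j$, so $Y'\in S$ by Lemma~\ref{lem:limit}(b). The component of $S$ through $Y'$ lies in $K_j$. It therefore avoids an open hyperbolic ball with $Y'$ on its boundary, and this is also a Euclidean ball. So the tangent cones at $Y'$ lie in a half-space. A stationary cone in a half-space is supported in the bounding hyperplane, so $Y'$ is a regular point.

In the same way $X$ is a regular point of $S$. Let $\Gamma\subset K_i$ be the component of $S$ through $X$. On $\reg\Gamma$ define the continuous function
\[
\Psi(X')=\min_{Y'\in K_j}\Phi(X',Y') .
\]
It attains its minimum $\log\rho_{ij}$ at $X$.

Suppose that a $C^2$ function $\varphi$ touches $\Psi$ from below at $X'$. By the remark, Lemma~\ref{lem:twopoint} applies, with $M'$ a piece of $S$ around a nearest point $Y'$. It gives $\cL\varphi\le3|\nabla\varphi|^2$ at $X'$. Equivalently, $-\exp(-3\Psi)$ is a viscosity supersolution of the linear equation $\cL v=0$ on the connected manifold $\reg\Gamma$. By the strong minimum principle \cite{Cal58}, $\Psi$ is constant.

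Thus every $X'\in\reg\Gamma$, together with a nearest point $Y'$, minimizes $\Phi$ on $K_i\times K_j$. The last assertion of Lemma~\ref{lem:twopoint} shows that $\reg\Gamma$ is totally geodesic, so it lies in a hyperplane $H$. It is open and closed in the connected set $(H\cap\HH)\setminus\sing S$. Hence
\[
\Gamma=H\cap\HH\subset K_i .
\]
If $H$ is vertical, then (i) holds. Otherwise $K_i$ contains the part of $\HH$ below $H$, and (ii) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that there is a system with $m=3$, and fix a blow-down. Let
\[
I=\{i:\ P_i\ne\emptyset\}.
\]
For $j\notin I$ let $\Pi_j$ be given by Lemma~\ref{lem:alternative}. By Lemma~\ref{lem:limit}(a),(b), no point of one of the sets $K_i$ is interior to another. Hence
\begin{equation}\label{eq:disjoint}
\Pi_j\cap\Pi_k=\emptyset,\qquad P_i\cap\Pi_j=\emptyset\qquad(i\in I,\quad j,k\notin I,\quad j\ne k).
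\end{equation}

We take two further limits. First we translate the blow-down by $-\ell e$ and let $\ell\to\infty$ along a subsequence. The sets $K_i-\ell e$ converge to $P_i\times\R$. The varifolds converge to a stationary varifold in $\R^{n+1}$ whose mass in each ball of radius $r$ is at most $C_nr^n$.

Next we dilate by factors tending to zero. By the monotonicity formula, a subsequence of the varifolds converges to a cone, possibly zero, with support $S^*$. We may assume that the dilates of $P_i$ converge to closed sets $P_i^*$. For $i\in I$ the set $P_i^*$ contains the origin.

By a diagonal argument, this cone and the sets $P_i^*\times\R$ form a limit configuration in $\R^{n+1}$. Since $S^*$ is a cone, it is connected or empty. By Lemma~\ref{lem:limit}(d), the set $\R^{n+1}\setminus S^*$ has at most two components. By Lemma~\ref{lem:limit}(a),(b), each $P_i^*\times\R$ with $i\in I$ contains one of them, and different indices give different components.

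For $j\notin I$, let $\Pi_j^*$ be the translate of $\Pi_j$ whose boundary passes through the origin. Then \eqref{eq:disjoint} holds also for the starred sets. There are four cases.
\begin{itemize}
\item If $|I|=3$, there would be three components, which is impossible.
\item If $I=\{1,2\}$, then $P_1^*\cup P_2^*=\R^n$. This leaves no room for $\Pi_3^*$.
\item If $I=\{1\}$, then $\Pi_2^*$ and $\Pi_3^*$ are opposite half-spaces. So $P_1^*$ lies in a hyperplane, although it has interior points.
\item If $I=\emptyset$, we have three pairwise disjoint open half-spaces, which is impossible.
\end{itemize}
Up to relabelling these are all the cases, so the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nodal}]
Each component $D$ of $\{v\ne c\}$ gives a phase $|v-c|\chi_D$ as in Definition~\ref{def:system}. So there are at most two components. By the strong maximum principle, both $\{v>c\}$ and $\{v<c\}$ are non-empty.
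\end{proof}

\section{Junction points of multiphase minimal graphs}

We close by returning to the setting of \cite{CTV05,KSS26}, in which the phases are coupled by differential inequalities. For the minimal surface operator and $m\ge2$ phases, the corresponding condition is
\begin{equation}\label{eq:classS}
\cM\Big(u_j-\sum_{\ell\ne j}u_\ell\Big)\le0\qquad\text{for }j=1,\dots,m,
\end{equation}
in the sense of distributions. On a bounded domain any number of phases can meet at a point.

\begin{example}
Let $m\ge3$, and let $G$ be the sector $\{r<1,\ |\vartheta|<\pi/m\}$ of the unit disc. Since $G$ is convex, the Dirichlet problem for $\cM$ is solvable for continuous data \cite{GT01}. Take data that are even in $\vartheta$, vanish on the two radii, and are positive on the open arc. Let $u_1$ be the solution, extended by zero. Let $u_2,\dots,u_m$ be its successive rotations by $2\pi/m$.

By Schwarz reflection, the difference of two neighbouring phases solves the equation across their common radius. Across that radius the negative of their sum has a concave corner. The origin is removable, because the flux field is bounded. Hence \eqref{eq:classS} holds in the disc, and all $m$ phases meet at the origin.
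\end{example}

In the whole space there are no such junctions. This is a multiphase form of Bernstein's theorem.

\begin{corollary}
Let $(u_1,\dots,u_m)$, $m\ge2$, be a locally Lipschitz segregated state that satisfies \eqref{eq:classS} in $\R^n$. Then, after relabelling, $u_j=0$ for $j\ge3$, and $u_1-u_2$ is an entire solution of the minimal surface equation. If $n\le7$, then $u_1-u_2$ is affine.
\end{corollary}

\begin{proof}
In $\{u_i>0\}$, condition \eqref{eq:classS} gives $\cM u_i\le0$ for $j=i$, and $\cM u_i\ge0$ for any $j\ne i$. So $u_i$ is a locally Lipschitz weak solution there, and hence is smooth \cite{GT01}. By Theorem~\ref{thm:main}, at most two phases are non-zero, say among $u_1$ and $u_2$. Now \eqref{eq:classS} for $j=1$ and $j=2$ gives $\cM(u_1-u_2)=0$. The last assertion is Bernstein's theorem in dimensions $n\le7$ \cite{Sim68}.
\end{proof}

\begin{thebibliography}{CTV05}

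\bibitem[ACF84]{ACF84}
H.~W. Alt, L.~A. Caffarelli, and A.~Friedman.
Variational problems with two phases and their free boundaries.
\emph{Trans. Amer. Math. Soc.}, 282:431--461, 1984.

\bibitem[And15]{And15}
B.~Andrews.
Moduli of continuity, isoperimetric profiles, and multi-point estimates in geometric heat equations.
\emph{Surv. Differ. Geom.}, 19:1--47, 2015.

\bibitem[Bre13]{Bre13}
S.~Brendle.
Embedded minimal tori in $S^3$ and the Lawson conjecture.
\emph{Acta Math.}, 211:177--190, 2013.

\bibitem[Cal58]{Cal58}
E.~Calabi.
An extension of E.~Hopf's maximum principle with an application to Riemannian geometry.
\emph{Duke Math. J.}, 25:45--56, 1958.

\bibitem[CTV05]{CTV05}
M.~Conti, S.~Terracini, and G.~Verzini.
A variational problem for the spatial segregation of reaction-diffusion systems.
\emph{Indiana Univ. Math. J.}, 54:779--815, 2005.

\bibitem[Fra66]{Fra66}
T.~Frankel.
On the fundamental group of a compact minimal submanifold.
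\emph{Ann. of Math.}, 83:68--73, 1966.

\bibitem[GT01]{GT01}
D.~Gilbarg and N.~S. Trudinger.
\emph{Elliptic partial differential equations of second order}.
Springer, Berlin, 2001.

\bibitem[Ilm96]{Ilm96}
T.~Ilmanen.
A strong maximum principle for singular minimal hypersurfaces.
\emph{Calc. Var. Partial Differential Equations}, 4:443--467, 1996.

\bibitem[IL90]{IL90}
H.~Ishii and P.-L. Lions.
Viscosity solutions of fully nonlinear second-order elliptic partial differential equations.
\emph{J. Differential Equations}, 83:26--78, 1990.

\bibitem[KSS26]{KSS26}
P.-Z. Kow, H.~Shahgholian, and T.~Sj\"odin.
Multiphase quadrature domains (existence and uniqueness).
arXiv:2604.27463, 2026.

\bibitem[LW01]{LW01}
P.~Li and J.~Wang.
Finiteness of disjoint minimal graphs.
\emph{Math. Res. Lett.}, 8:771--777, 2001.

\bibitem[MR05]{MR05}
W.~H. Meeks III and H.~Rosenberg.
The uniqueness of the helicoid.
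\emph{Ann. of Math.}, 161:727--758, 2005.

\bibitem[Nee09]{Nee09}
R.~W. Neel.
A martingale approach to minimal surfaces.
\emph{J. Funct. Anal.}, 256:2440--2472, 2009.

\bibitem[Nit65]{Nit65}
J.~C.~C. Nitsche.
On new results in the theory of minimal surfaces.
\emph{Bull. Amer. Math. Soc.}, 71:195--270, 1965.

\bibitem[SS81]{SS81}
R.~Schoen and L.~Simon.
Regularity of stable minimal hypersurfaces.
\emph{Comm. Pure Appl. Math.}, 34:741--797, 1981.

\bibitem[Sim83]{Sim83}
L.~Simon.
\emph{Lectures on geometric measure theory}.
Australian National University, Canberra, 1983.

\bibitem[Sim68]{Sim68}
J.~Simons.
Minimal varieties in Riemannian manifolds.
\emph{Ann. of Math.}, 88:62--105, 1968.

\bibitem[Spr02]{Spr02}
J.~Spruck.
Two-dimensional minimal graphs over unbounded domains.
\emph{J. Inst. Math. Jussieu}, 1:631--640, 2002.

\bibitem[Tka09]{Tka09}
V.~G. Tkachev.
Disjoint minimal graphs.
\emph{Ann. Global Anal. Geom.}, 35:139--155, 2009.

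\bibitem[Wei05]{Wei05}
A.~Weitsman.
On the growth of minimal graphs.
\emph{Indiana Univ. Math. J.}, 54:617--625, 2005.

\end{thebibliography}

\end{document}
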